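\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Directional maximal estimates along varieties]
{Sharp directional maximal estimates\\ along algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the maximal function over segments of all lengths, in $N$ directions lying on an $m$-dimensional real algebraic variety of any codimension. By running polynomial partitioning as a recursive algorithm in the set of directions, and combining it with a bound for the complexity of lower envelopes, we show that the largest possible $L^2$ norm is comparable to $N^{\frac{m-1}{2m}}$ when $m\ge2$ and to $\log N$ when $m=1$. This answers a question of Di~Plinio and Parissis. Truncated Hilbert transforms and multiparameter averages are also treated.
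\end{abstract}

\maketitle

\section{Introduction}

We consider the directional maximal operator associated with a finite set $V\subset\R^n\setminus\{0\}$,
\[
M_Vf(x):=\max_{v\in V}M_vf(x),\qquad M_vf(x):=\sup_{r>0}\frac1{2r}\int_{-r}^r|f(x-tv)|\,\ud t .
\]
Given a real algebraic variety $\mathbf Z\subseteq S^{n-1}$ of dimension $m$, the problem is to find the order of growth of the best constant $\mathfrak M_{\mathbf Z}(N)$ in the inequality
\begin{equation}\label{M}\tag{$\mathrm M_{\mathbf Z}$}
\|M_Vf\|_{L^2(\R^n)}\le \mathfrak M_{\mathbf Z}(N)\,\|f\|_{L^2(\R^n)},\qquad V\subset\mathbf Z,\quad \#V\le N .
\end{equation}
The trivial bound is $O(N^{1/2})$. In the plane the answer is $\log N$, by work of Str\"omberg~\cite{Str} for equally spaced directions and of Katz~\cite{Katz} in general. In higher dimensions the expected exponent depends on $m$ alone, and is
\[
\theta_m:=\frac{m-1}{2m}.
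\]

Most earlier results fix the length of the segments or assume that the directions are evenly spread; see \cite{Cor,Dem,Kim} and the survey \cite{DPsurvey}. For segments of one length, Di~Plinio and Parissis \cite{DP21} proved the bound $O_\varepsilon(N^{\theta_m+\varepsilon})$ on every variety, and raised the question of finding any nontrivial bound when all lengths are allowed. For curves that question goes back to Christ, Duoandikoetxea and Rubio de Francia \cite{CDR}. Very recently, Di~Plinio and Parissis \cite{DP26} obtained the bound $\exp(C\sqrt{\log N})$ for algebraic curves, deduced $\mathfrak M_{S^2}(N)\lesssim N^{1/4}(\log N)^C$, and asked for an extension to varieties of dimension two and higher in $\R^n$, $n\ge4$. We determine the order of growth for every variety.

\begin{theorem}\label{intro theorem}
Let $\mathbf Z\subseteq S^{n-1}$ be a real algebraic variety, or more generally a semialgebraic set, of dimension $m\ge1$. Then, for $N\ge2$,
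\[
\mathfrak M_{\mathbf Z}(N)\sim
\begin{cases}
\log N&\text{if }m=1,\\
N^{\frac{m-1}{2m}}&\text{if }m\ge2.
\end{cases}
\]
The constants depend only on $n$ and on the number and degrees of the polynomials that define $\mathbf Z$.
\end{theorem}

The theorem is aimed at varieties of positive codimension, which may be curved and singular. For these the bound is smaller, by a power of $N$, than the best one that can hold for arbitrary directions in $\R^n$. There is no loss of $N^\varepsilon$, so the theorem also improves the single-length estimate of \cite{DP21}. The comparison with earlier work is summarised in Figure~\ref{table}.

\begin{figure}[h]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
variety & lengths & earlier bound & Theorem \ref{intro theorem}\\
\hline
$m=1$, $n\ge3$ & all & $\exp(C\sqrt{\log N})$ \cite{DP26} & $\log N$\\
$2\le m\le n-2$ & one & $N^{\theta_m+\varepsilon}$ \cite{DP21} & $N^{\theta_m}$\\
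$2\le m\le n-2$ & all & left open in \cite{DP21,DP26} & $N^{\theta_m}$\\
\hline
\end{tabular}
\caption{Upper bounds for $N$ arbitrary directions on a variety.}\label{table}
\end{figure}

The proof covers two further operators. The first is
\[
H^*_Vf(x):=\max_{v\in V}\,\sup_{r>0}\Big|\int_{|t|>r}f(x-tv)\,\frac{\ud t}{t}\Big|,
\]
whose untruncated version was studied by Kim and Pramanik \cite{KP}. The second is the strong maximal operator associated with a finite set of frames $W\subset(S^{n-1})^L$,
\[
M_Wf(x):=\max_{(v_1,\dots,v_L)\in W}\ \sup_{r_1,\dots,r_L>0}\ \frac1{2^L}\int_{[-1,1]^L}\Big|f\Big(x-\sum_{i=1}^L t_ir_iv_i\Big)\Big|\,\ud t .
\]

\begin{theorem}\label{variants}
The upper bounds of Theorem~\ref{intro theorem} also hold for $H_V^*$. They hold for $M_W$, with constants depending also on $L$, whenever $W$ consists of at most $N$ points of an $m$-dimensional semialgebraic subset of $(S^{n-1})^L$.
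\end{theorem}

Our approach is modelled on the work of Hickman and Rogers \cite{HR} on Fourier restriction. They unroll Guth's polynomial partitioning induction \cite{Guth} into a recursion which passes pieces of the function down to varieties of ever lower dimension. They then improve its output with a counting theorem for direction-separated tubes. We run such a recursion in the set of directions, where polynomial partitioning was first used in~\cite{DP21}. A new mechanism for lowering the dimension is needed, and the place of their counting theorem is taken by a bound for lower envelopes.

The remaining sections are arranged in the following way.
\begin{itemize}
\item In Section~\ref{reduction} both theorems are reduced to an estimate for Poisson integrals, and the lower bounds are proved.
\item Section~\ref{notation} fixes the notation, and Section~\ref{overview} describes the argument.
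\item Sections~\ref{lowering} and~\ref{partitioning} contain the lemma that lowers the dimension and the facts about partitioning.
\item The recursive algorithm, which gives the result up to $N^\varepsilon$, is in Section~\ref{algorithm}.
\item The envelope bound is proved in Section~\ref{envelopes} and turned into a power saving in Section~\ref{saving}.
\item Section~\ref{proof} removes the $N^\varepsilon$, and Section~\ref{remarks} contains some further comments.
\end{itemize}

\section{Reduction to Poisson estimates}\label{reduction}

For $w\in\R^n$, the Poisson average
\[
P_wf(x):=\frac1\pi\int_\R f(x-sw)\,\frac{\ud s}{1+s^2}
\]
has multiplier $e^{-|w\cdot\xi|}$. It satisfies $|P_{rw}f|\le M_wf$, where $M_0f:=|f|$. In the other direction, $M_wf\le\pi\sup_{r>0}P_{rw}f$ when $f\ge0$. We work with a class of products of such averages which is preserved when the dimension is lowered. The complexity of a semialgebraic set or map is defined in Section~\ref{notation}.

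\begin{definition}
A \emph{family} $\cF$ of dimension $m\ge0$ and complexity at most $E$ consists of $L\le E$ semialgebraic maps $w_i\colon\R^m\to\R^n$ and a semialgebraic set $A\subseteq\R^m\times\R^n$, all of complexity at most $E$, such that
\[
w_i(z)\cdot\xi\ge0\qquad\text{for all }(z,\xi)\in A\text{ and }1\le i\le L.
\]
Write $A_z:=\{\xi:(z,\xi)\in A\}$. For $z\in\R^m$ and finite $X\subset\R^m$, let
\[
S_zf(x):=\sup_{t\in[0,\infty)^L}\frac1{(2\pi)^n}\Big|\int_{A_z}e^{ix\cdot\xi-\sum_it_iw_i(z)\cdot\xi}\,\widehat f(\xi)\,\ud\xi\Big|,\qquad S_Xf:=\max_{z\in X}S_zf .
\]
\end{definition}

Here and below $\widehat f\in L^1\cap L^2$, and $f_G$ is the function with Fourier transform $\one_G\widehat f$. On $A_z$ the factor $e^{-t_iw_i(z)\cdot\xi}$ is the multiplier of $P_{t_iw_i(z)}$. Thus $S_zf\le M_{w_1(z)}\cdots M_{w_L(z)}f_{A_z}$, and the Hardy--Littlewood theorem gives
\begin{equation}\label{single}
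\|S_zf\|_2\lesssim\|f\|_2 .
\end{equation}
This is the classical argument for Hardy spaces on tubes over polygonal cones \cite[Chapter~III]{SW}. Everything will follow from the next theorem.

\begin{theorem}\label{main theorem}
Let $\cF$ be a family of dimension $m$ and complexity at most $E$, and let $X\subset\R^m$ have $N\ge1$ points. Then
\[
\|S_Xf\|_2\le C_{n,m,E}\,\|f\|_2\cdot
\begin{cases}
\log 2N&\text{if }m=1,\\
N^{\theta_m}&\text{if }m\ge2.
\end{cases}
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{intro theorem} and \ref{variants}, assuming Theorem~\ref{main theorem}]
We begin with $M_W$, which reduces to $M_V$ when $L=1$. We may suppose that $0\le f\in C_c^\infty$, so that $M_Wf\le\pi^L\sup P_{r_1v_1}\cdots P_{r_Lv_L}f$. For almost every $\xi$,
\[
\prod_{i}e^{-r_i|v_i\cdot\xi|}=\sum_{\sigma\in\{\pm1\}^L}\one_{\{\sigma_iv_i\cdot\xi>0\text{ for all }i\}}\,e^{-\sum_ir_i\sigma_iv_i\cdot\xi}.
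\]
By fact (F3) below, $W$ is covered by the images of boundedly many semialgebraic maps on $\R^m$. Each map and each $\sigma$ give a family, to which Theorem~\ref{main theorem} applies.

The Hilbert transform in direction $v$, truncated at $r$, differs by $O(M_vf)$ from a multiple of the conjugate Poisson integral. The latter has multiplier $-i\sgn(v\cdot\xi)e^{-r|v\cdot\xi|}$, so the same splitting bounds $H_V^*$.

We turn to the lower bounds. After a rotation, $\mathbf Z$ contains the directions of the vectors $(1,s,\phi(s))$ for all small $s\in\R^m$, where $\phi$ is continuous and $\phi(0)=0$. Let $K:=\lfloor N^{1/m}\rfloor$, and let $s$ run over the $K^m$ points of $(K^{-1}\mathbb Z)^m\cap[0,1)^m$. The norm of $M_V$ is unchanged by invertible linear maps and by rescaling the individual vectors. Hence the vectors $(1,\eta s,\phi(\eta s))$ give the same norm as the vectors $(1,s,\phi(\eta s))$. Letting $\eta\to0$ and using Fatou's lemma, we see that $\mathfrak M_{\mathbf Z}(N)$ is at least the norm of $M_{V_0}$ on $L^2(\R^{m+1})$, where $V_0:=\{(1,s)\}$.

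Through each point $x=x_0(1,\tilde s)$, with $1\le x_0\le K$ and $\tilde s\in[0,1]^m$, there is a line with direction in $V_0$ that passes within $O(1)$ of the origin. If $f$ is the indicator of a large fixed ball, then $M_{V_0}f(x)\gtrsim|x|^{-1}$ at these points. This gives the lower bound $K^{(m-1)/2}\sim N^{\theta_m}$. When $m=1$, take instead $f(x)=|x|^{-1}\one_{\{1\le|x|\le2K\}}$. Then $\|f\|_2\sim(\log 2K)^{1/2}$, while $M_{V_0}f(x)\gtrsim|x|^{-1}\log|x|$ at those of the above points with $|x|$ large. This gives the lower bound $\log N$.
\end{proof}

\section{Notational conventions}\label{notation}

Implicit constants may depend on $n$, $m$, $E$ and a small exponent $\varepsilon>0$. Any other dependence is shown by a subscript. We put $\theta_0:=0$. Points of the parameter space are written $z=(z',y)\in\R^{m-1}\times\R$, and the last direction is called \emph{vertical}. The zero set of a polynomial $P$ is $Z(P)$. When $\|f\|_2=1$, we use the probability measure
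\[
\mu(G):=\|f_G\|_2^2
\]
on frequency space. The inequality $\|\max_\alpha|g_\alpha|\|_2^2\le\sum_\alpha\|g_\alpha\|_2^2$ is used without comment.

A set has \emph{complexity} at most $E$ if it is a Boolean combination of sign conditions on at most $E$ polynomials of degree at most $E$. The complexity of a map is that of its graph. We need the following standard facts; see \cite{BPR}.
\begin{enumerate}[(F1)]
\item A set defined from sets of complexity $O(1)$ by a first-order formula of length $O(1)$, with arbitrary real parameters, has complexity $O(1)$. Such a set has $O(1)$ connected components, each of complexity $O(1)$.
\item A map on $\R^m$ of complexity $O(1)$ is $C^1$ away from the zero set of a nonzero polynomial of degree $O(1)$.
\item A set of complexity $O(1)$ and dimension at most $d$ is covered by the images of $O(1)$ maps on $\R^d$ of complexity $O(1)$. The boundary of a semialgebraic subset of $\R^m$ has dimension less than $m$.
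\item Any $\rho$ subsets of $\R^d$ of complexity $O(1)$, where $d\ge1$, give rise to $O(\rho^d)$ patterns of membership.
\end{enumerate}

\section{Overview}\label{overview}

\subsection{Lower envelopes}
Call $U\subseteq\R^m$ an \emph{upper set} if $(z',y)\in U$ implies that $(z',\tilde y)\in U$ for all $\tilde y\ge y$. By (F4), $\rho$ semialgebraic sets produce $O(\rho^m)$ patterns of membership. For upper sets, only a small fraction of this number can come from points that lie in few of the sets.

\begin{theorem}\label{envelope theorem}
Let $m\ge2$. There is $\gamma=\gamma(m,E)\in(0,1]$ with the following property. Let $U_1,\dots,U_\rho\subseteq\R^m$ be upper sets of complexity at most $E$, and write $I(z):=\{i:z\in U_i\}$. Then, for every integer $k\ge1$,
\[
\#\big\{I(z):z\in\R^m,\ \#I(z)\le k\big\}\lesssim k^\gamma\rho^{m-\gamma}.
\]
\end{theorem}

This is a weak form of Sharir's theorem on lower envelopes \cite{Sharir}, which permits any $\gamma<1$ for surfaces in general position. Any positive $\gamma$ will do for us. Section~\ref{envelopes} gives a direct proof with no hypothesis of general position.

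\subsection{The shape of the argument}
Partition $X$ with a polynomial of degree $D$. To each frequency $\xi$ we attach a hypersurface in $\R^m$ of bounded degree, which meets only $O(D^{m-1})$ of the $O(D^m)$ cells. The frequencies whose hypersurfaces meet a given cell are passed to the next step of the recursion. This count produces the exponent $\theta_m$. Splitting frequencies in this way is familiar from \cite{NSW,DP21,KP}.

The difficulty is with the frequencies that miss the cell. Even if $w(z)\cdot\xi$ keeps one sign there, it can take values of many different sizes, and each size is seen by a different length of segment. Suppose that the vectors $w(z)$ lay in a cone with boundedly many generators, all pairing nonnegatively with these $\xi$. Then \eqref{single} would control all directions and lengths at once. For a curved variety there need be no such cone. We show, however, that there is one for each vertical segment in the cell. The segments depend on only $m-1$ parameters, so the frequencies that miss the cell see a family of dimension $m-1$. This plays the part of the tangential case in \cite{HR}, and it is the reason for allowing several vectors $w_i$.

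\subsection{Removing the loss}
With $D$ constant, the recursion loses a constant at each step and so $N^\varepsilon$ in total. To avoid this we use partitions of large degree. Their cells are too complicated for the vertical segments to be described with bounded complexity. We therefore cut the segments off at the hypersurfaces of a few randomly chosen frequencies. The remaining hypersurfaces can enter a segment only close to their lower or upper envelope. By Theorem~\ref{envelope theorem} this happens in few ways, and the resulting power saving absorbs the $\varepsilon$.

\section{Lowering the dimension}\label{lowering}

Fix a family $\cF$ of dimension $m\ge1$.

\subsection{Derived vectors}
For $u\in\R^n\setminus\{0\}$, let $[u]$ be the positive multiple of $u$ whose first nonzero coordinate is $\pm1$, and let $[0]:=0$. Define
\[
u_{i,0}:=[w_i],\qquad u_{i,k+1}:=[\partial_yu_{i,k}]\qquad(0\le k<n),
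\]
with the value $0$ where the derivative does not exist. By (F1) and (F2), these maps have complexity $O(1)$ and are $C^1$ on $\Omega:=\{p\ne0\}$, for some nonzero polynomial $p$ of degree $O(1)$.

By continuity and the normalisation, near each point of $\Omega$ the vector $u_{i,k}$ either vanishes identically or has a constant initial block $(0,\dots,0,\pm1)$. Differentiation kills this block. So the position of the first nonzero coordinate increases strictly with $k$, and on $\Omega$ we have
\begin{equation}\label{ode}
\partial_yu_{i,k}=\omega_{i,k}\,u_{i,k+1}\quad(0\le k<n),\qquad u_{i,n}=0,
\end{equation}
with continuous functions $\omega_{i,k}\ge0$. The $u_{i,k}$ are the generalised derivatives from the theory of Tchebycheff systems \cite{KS}. That theory is also used in \cite{DP26}, to approximate a curve by curves in its osculating hyperplanes.

The \emph{signature} of a pair $(z,\xi)$ is
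\[
s(z,\xi):=\Big(\one_\Omega(z),\ \one_A(z,\xi),\ \big(\sgn(u_{i,k}(z)\cdot\xi)\big)_{1\le i\le L,\ 0\le k<n}\Big).
\]
It takes $O(1)$ values.

\subsection{Vertical segments}
Let $a,b\colon\R^{m-1}\to\R$ be semialgebraic functions, and put
\[
J(z'):=\{z'\}\times[b(z'),a(z')],\qquad \Gamma(z'):=\{\xi: s(\,\cdot\,,\xi)\text{ is constant on }J(z')\}.
\]

\begin{lemma}\label{lowering lemma}
There are $O(1)$ families $\cF^\sigma$ of dimension $m-1$, with complexity bounded in terms of $n$, $m$, $E$ and the complexities of $a$ and $b$, such that
\[
S_zf_{\Gamma(z')}\le\sum_\sigma S^\sigma_{z'}f\qquad\text{whenever }z=(z',y)\in\Omega\cap J(z').
\]
\end{lemma}

\begin{proof}
Let $\sigma$ range over the values of the signature whose first two entries are $1$. Define
\[
A^\sigma:=\{(z',\xi): b(z')\le a(z')\text{ and }s(\,\cdot\,,\xi)=\sigma\text{ on }J(z')\}.
\]
For $z$ as in the statement, $A_z\cap\Gamma(z')$ is the disjoint union of the sets $A^\sigma_{z'}$.

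Put $\sigma_{i,k}:=-1$ if the corresponding entry of $\sigma$ is negative, and $\sigma_{i,k}:=1$ otherwise, including when $k=n$. By the definition of a family, $\sigma_{i,0}=1$. Let $e_{i,k}:=b(z')$ if $\sigma_{i,k}=\sigma_{i,k+1}$, and $e_{i,k}:=a(z')$ otherwise. The vectors
\[
w^\sigma_{i,k}(z'):=\sigma_{i,k}\,u_{i,k}(z',e_{i,k})\qquad(1\le i\le L,\ 0\le k<n)
\]
pair nonnegatively with every $\xi\in A^\sigma_{z'}$. Together with $A^\sigma$ they form the family $\cF^\sigma$.

Suppose that $A^\sigma_{z'}$ is nonempty, so that $J(z')\subset\Omega$. Suppress $i$ and $z'$. By \eqref{ode}, for $b\le y\le a$,
\[
\sigma_ku_k(y)=w_k^\sigma+\sigma_k\sigma_{k+1}\int_{e_k}^y\omega_k(\tau)\,\sigma_{k+1}u_{k+1}(\tau)\,\ud\tau .
\]
The choice of $e_k$ gives $\sigma_k\sigma_{k+1}(y-e_k)\ge0$. Starting from $u_n=0$, downward induction on $k$ now shows that $\sigma_ku_k(y)$ lies in the closed convex cone generated by $w_k^\sigma,\dots,w_{n-1}^\sigma$. In particular $w_i(z)$ is a nonnegative combination of the $w^\sigma_{i,k}(z')$. Hence so is $\sum_it_iw_i(z)$, for every $t\in[0,\infty)^L$. This means that $S_zf_{A^\sigma_{z'}}\le S^\sigma_{z'}f$, and summing over $\sigma$ completes the proof.
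\end{proof}

\section{Polynomial partitioning}\label{partitioning}

The \emph{cells} of a polynomial $P$ are the connected components of $\R^m\setminus Z(P)$. Part (i) of the next theorem is due to Guth and Katz \cite{GK}. Part (ii) is contained in \cite[Theorem~A.2]{ST}.

\begin{theorem}\label{partitioning theorem}
Let $D\ge1$.
\begin{enumerate}[(i)]
\item For every finite $Y\subset\R^m$ there is a nonzero polynomial of degree at most $D$, each of whose cells contains $O_m(D^{-m}\#Y)$ points of $Y$.
\item A nonzero polynomial of degree at most $D$ has $O_m(D^m)$ cells. The zero set of a nonzero polynomial of degree at most $d$ meets $O_{m,d}(D^{m-1})$ of them.
\end{enumerate}
\end{theorem}

We now attach a hypersurface to each frequency. For fixed $(z',\xi)$, the line splits into $O(1)$ maximal intervals, possibly single points, on which $y\mapsto s(z',y,\xi)$ is constant. Number them from below, and let $\iota(z,\xi)$ be the number of the one that contains $y$. Then $\iota$ is nondecreasing in $y$. It takes the same value at both ends of a vertical segment if and only if $s$ is constant along that segment.

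By (F1), the level sets of $(s,\iota)$ have complexity $O(1)$. Let $Q(z,\xi)$ be the product of $p(z)$ and all the nonzero polynomials used to describe them. For $O\subseteq\R^m$, the set of frequencies that \emph{cross} $O$ is
\[
\cC(O):=\{\xi: Q(z,\xi)=0\text{ for some }z\in O\}.
\]
It increases with $O$, and it has two further properties.
\begin{enumerate}[(C1)]
\item If $O$ is connected and $\xi\notin\cC(O)$, then $O\subseteq\Omega$, and $s(\,\cdot\,,\xi)$ and $\iota(\,\cdot\,,\xi)$ are constant on $O$.
\item Almost every $\xi$ crosses $O(D^{m-1})$ cells of any nonzero polynomial of degree at most $D$.
\end{enumerate}
The first follows from the definition of $Q$. The second follows from Theorem~\ref{partitioning theorem}, because $Q(\,\cdot\,,\xi)$ is a nonzero polynomial of degree $O(1)$ for almost every $\xi$.

\section{The recursive algorithm}\label{algorithm}

\begin{proposition}\label{lossy}
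For every family of dimension $m\ge0$, every set $X$ of $N$ points and every $\varepsilon>0$,
\[
\|S_Xf\|_2\lesssim N^{\theta_m+\varepsilon}\|f\|_2 .
\]
\end{proposition}

When $m=0$ there is only one point, and this is \eqref{single}. Let $m\ge1$, and assume the proposition in dimension $m-1$ for families of every complexity.

\medskip\noindent\underline{\texttt{Input.}} The family $\cF$, the set $X$, the function $f$, and a large degree $D$.

\medskip\noindent\underline{\texttt{Output.}} For each $j\ge0$, a finite collection $\cN_j$ of pairs $(Y,G)$, with $\emptyset\ne Y\subseteq X$ and $G\subseteq\R^n$. Each pair comes with a function $T_{Y,G}\ge0$.

\medskip\noindent\underline{\texttt{Initial step.}} The collection $\cN_0$ consists of $(X,\R^n)$.

\medskip\noindent\underline{\texttt{Stopping condition.}} If $(Y,G)\in\cN_j$ and $\#Y=1$, put $T_{Y,G}:=S_Yf_G$. This pair has no successors.

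\medskip\noindent\underline{\texttt{Recursive step.}} Otherwise, let $P$ be given by Theorem~\ref{partitioning theorem}(i) for $Y$ and $D$. For each cell $O$ of $P$ that meets $Y$, place the pair $(Y\cap O,\,G\cap\cC(O))$ in $\cN_{j+1}$. Put
\[
T_{Y,G}:=\max\Big\{S_{Y\cap Z(P)}f_G,\ \max_OS_{Y\cap O}f_{G\setminus\cC(O)}\Big\}.
\]

\medskip
The output has four properties, in which $C\ge1$ is a constant independent of $D$. We take $D^m\ge2C$.

\medskip\noindent\underline{Property I.} If $(Y,G)\in\cN_j$, then $\#Y\le N_j:=N(CD^{-m})^j$.

This follows from Theorem~\ref{partitioning theorem}(i). In particular, $\cN_j$ is empty once $N_j<1$, which happens after $O(\log 2N)$ steps.

\medskip\noindent\underline{Property II.} $\sum_{(Y,G)\in\cN_j}\|f_G\|_2^2\le(CD^{m-1})^j\|f\|_2^2$.

This follows from (C2) and Plancherel's theorem.

\medskip\noindent\underline{Property III.} $S_Xf\le\sum_j\max_{(Y,G)\in\cN_j}T_{Y,G}$.

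Indeed, let $z\in Y$. If the stopping condition holds, or if $z\in Z(P)$, then $S_zf_G\le T_{Y,G}$. If $z$ lies in a cell $O$, then $S_zf_G\le T_{Y,G}+S_zf_{G\cap\cC(O)}$, and we iterate.

\medskip\noindent\underline{Property IV.} $\|T_{Y,G}\|_2\lesssim_D(\#Y)^{\theta_{m-1}+\varepsilon}\|f_G\|_2$.

If $\#Y=1$ this is \eqref{single}. Otherwise, (F3) shows that $Z(P)$ is covered by the images of $O_D(1)$ maps on $\R^{m-1}$ of complexity $O_D(1)$. Composing $\cF$ with these maps gives families of dimension $m-1$, so the induction hypothesis bounds $S_{Y\cap Z(P)}f_G$.

Now fix one of the $O_D(1)$ cells $O$. By (C1) we may assume that $O\subseteq\Omega$, since otherwise $G\setminus\cC(O)$ is empty. For small $\eta>0$, the compact set
\[
O_\eta:=\{z\in O:|z|\le\eta^{-1},\ \operatorname{dist}(z,Z(P))\ge\eta\}
\]
contains $Y\cap O$. Its complexity is $O_D(1)$, uniformly in $\eta$. Each vertical line meets $O_\eta$ in $O_D(1)$ disjoint compact intervals. The endpoints of the $l$th interval define functions $b_l\le a_l$ of complexity $O_D(1)$, which we set to be zero where there is no such interval.

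Consider the points $z\in Y\cap O$ that lie in the $l$th interval above $z'$. For these points the corresponding segment $J(z')$ lies in $O$, so (C1) gives $G\setminus\cC(O)\subseteq\Gamma(z')$. Apply Lemma~\ref{lowering lemma} to $f_{G\setminus\cC(O)}$, and then the induction hypothesis. Summing over $l$ and $O$ proves Property~IV.

\begin{proof}[Proof of Proposition~\ref{lossy}]
Since $2m\theta_m=m-1$, we can fix $D=O(1)$ so large that $CD^{m-1}\le(D^m/C)^{2\theta_m+2\varepsilon}$. The four properties then give
\[
\|S_Xf\|_2\lesssim\sum_{j:N_j\ge1}N_j^{\theta_{m-1}+\varepsilon}\Big(\frac N{N_j}\Big)^{\theta_m+\varepsilon}\|f\|_2\lesssim N^{\theta_m+\varepsilon}(\log 2N)\,\|f\|_2 .
\]
As $\varepsilon>0$ is arbitrary, this closes the induction.
\end{proof}

\section{Counting near the envelope}\label{envelopes}

In this section we prove Theorem~\ref{envelope theorem}. If $k\ge\rho$ it follows from (F4), so suppose that $k<\rho$.

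\subsection{Perturbing the sets}
For each pattern to be counted, choose a point that realises it. Let $K$ be a closed cube containing all these \emph{witnesses}. Write $U_i$ as a finite union of sets defined by equations and strict inequalities $P>0$. Replace each such inequality by $P\ge\eta$, and intersect with $K$. For small $\eta>0$ we obtain a compact subset of $U_i$ that contains the same witnesses as $U_i$. Add $\{0\}\times[0,\infty)$ to it, and take a small closed neighbourhood of the result. This gives a closed upper set of complexity $O(1)$, with the same witnesses and none on its boundary.

Finally, translate each set by a small generic vector. By (F3), the translations for which $m+1$ given boundaries have a common point form a set of dimension at most $m+(m+1)(m-1)<m(m+1)$. We may therefore assume that the $U_i$ are closed, that each pattern to be counted is realised in $K$, and that no point lies on more than $m$ of the boundaries.

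\subsection{From patterns to $m$-tuples}
Call a set $T$ of $m$ indices \emph{$k$-exposed} if some point lies in every $U_i$ with $i\in T$ and in at most $k$ of the other sets.

Let $I$ be a pattern to be counted, and let $z$ be the lexicographically least point of the closure of $\{\zeta\in K:I(\zeta)=I\}$. Put $T:=\{i:z\in\partial U_i\}$, so that $\#T\le m$. Near $z$, membership of $U_i$ is constant for each $i\notin T$. Consequently $I\setminus T=I(z)\setminus T$, and $z$ is a local lexicographic minimum of the closure of
\[
\{\zeta\in K:I(\zeta)\cap T=I\cap T\}.
\]
This set has complexity $O(1)$. Its closure has only countably many local lexicographic minima, since each is the least point of the closure in some rational ball. By (F1) there are then only $O(1)$ of them. Thus $T$ and $I\cap T$ determine $z$, and hence $I$, up to $O(1)$ possibilities.

The sets $T$ with fewer than $m$ elements account for $O(\rho^{m-1})$ patterns. If $\#T=m$, then the point $z$ shows that $T$ is $k$-exposed. It remains to show that there are $O(k^\gamma\rho^{m-\gamma})$ $k$-exposed sets.

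\subsection{The case of $0$-exposed sets}
We claim that, within any subcollection of $\rho'$ of the $U_i$, the number of $0$-exposed sets is $O((\rho')^{m-\gamma})$. A theorem of Erd\H os \cite{Erdos} states that an $m$-uniform hypergraph on $\rho'$ vertices has $O_{m,t}((\rho')^{m-1/t^{m-1}})$ edges, provided that it contains no complete $m$-partite subhypergraph with parts of size $t$. So it suffices to rule out the following configuration for some $t=O(1)$. There are sets $U_{l,j}$, for $1\le l\le m$ and $1\le j\le t$, and points $z_\alpha$, for $\alpha\in\{1,\dots,t\}^m$, such that
\[
z_\alpha\in U_{l,j}\quad\Longleftrightarrow\quad j=\alpha_l .
\]

The fibres of upper sets over a point $z'\in\R^{m-1}$ are totally ordered by inclusion. For $j<j'$, let $c_l(z';j,j'):=1$ if the fibre of $U_{l,j}$ strictly contains that of $U_{l,j'}$, and let $c_l(z';j,j'):=0$ otherwise. At $z'=z_\alpha'$ the value is $1$ if $j=\alpha_l$, and it is $0$ if $j'=\alpha_l$.

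Consider the $m$-tuples $(\Delta_1,\dots,\Delta_m)$ of three-element subsets of $\{1,\dots,t\}$. Colour each by the list of all values $c_l(z'_\alpha;j,j')$ with $\alpha\in\prod_l\Delta_l$ and $j<j'$ in $\Delta_l$, recorded according to the positions of the indices in the $\Delta_l$. There are $O_m(1)$ colours. Given $t_0$, take $t$ large in terms of $t_0$ and $m$. The product Ramsey theorem \cite{GRS} then provides a subset of size $t_0$ in each of the $m$ parts such that all $m$-tuples drawn from these subsets have the same colour. Relabel each subset, in order, as $\{1,\dots,t_0\}$.

Let $\alpha\in\{2,\dots,t_0-1\}^m$, and fix $l$. Take $\Delta_l=\{j,j+1,\alpha_l\}$, and $\Delta_{l'}=\{\alpha_{l'}-1,\alpha_{l'},\alpha_{l'}+1\}$ for $l'\ne l$. Since the colour is constant, $c_l(z_\alpha';j,j+1)$ takes a single value $c^-$ for $j<\alpha_l-1$ and a single value $c^+$ for $j>\alpha_l$. As $j$ runs from $1$ to $t_0-1$, these values therefore form the word
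\[
c^-\cdots c^-\,0\,1\,c^+\cdots c^+,
\]
with the displayed $1$ in position $\alpha_l$. Whatever $c^\pm$ are, the block $01$ occurs exactly once, so the word determines $\alpha_l$.

It follows that the $m(t_0-1)$ sets $\{z':c_l(z';j,j+1)=1\}$ give rise to at least $(t_0-2)^m$ patterns of membership. They are subsets of $\R^{m-1}$ of complexity $O(1)$, so (F4) allows only $O(t_0^{m-1})$. This is a contradiction for a suitable $t_0=O(1)$, and the claim holds with $\gamma=t^{1-m}$.

\subsection{Random sampling}
We finish with the argument of Clarkson and Shor~\cite{CS}. Keep each $U_i$ independently with probability $1/(2k)$. A given $k$-exposed set becomes $0$-exposed in the subcollection with probability at least $\frac12(2k)^{-m}$. The size $\rho'$ of the subcollection satisfies $\mathbb E(\rho')^{m-\gamma}\lesssim(\rho/k)^{m-\gamma}$. By the claim, the number of $k$-exposed sets is $O(k^m(\rho/k)^{m-\gamma})$, as required.\qed

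\section{Frequencies that miss a cell}\label{saving}

Throughout this section $m\ge2$ and $\theta:=\theta_m$, so that $2\theta=1-1/m$. The next estimate makes no reference to the complexity of the cell from which $Y$ comes.

\begin{proposition}\label{saving proposition}
There is $c=c(n,m,E)\in(0,\theta)$ with the following property. Let $Y\subset\Omega$ be finite, and suppose that $\iota(\,\cdot\,,\xi)$ is constant on $Y$ for each $\xi$ in a measurable set $G$. Then
\[
\|S_Yf_G\|_2\lesssim(\#Y)^{\theta-c}\|f_G\|_2 .
\]
\end{proposition}

After splitting $G$ into $O(1)$ parts, we may assume that $\iota=\iota_0$ on $Y\times G$. We may also assume that $f=f_G$ and $\|f\|_2=1$. Write $R:=\#Y$ and $\ell:=\log 2R$. Define
\[
U_\xi^+:=\{z:\iota(z,\xi)>\iota_0\},\qquad U^-_\xi:=\{z:\iota(z,\xi)<\iota_0\},\qquad B^\pm(z):=\{\xi:z\in U_\xi^\pm\}.
\]
Each $U_\xi^+$ is an upper set of complexity $O(1)$, and so is the reflection of $U_\xi^-$ in $\{y=0\}$. Both sets are disjoint from $Y$ when $\xi\in G$. Let $\gamma$ be the exponent that Theorem~\ref{envelope theorem} gives for these sets.

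\subsection{Choosing the ends of the segments}

\begin{lemma}\label{ceiling lemma}
Let $0<\delta\le1$. The set $Y$ can be split into $O(\ell/\delta)$ groups, each with a function $a\colon\R^{m-1}\to\R$ of complexity $O(1)$, such that
\[
y\le a(z')\qquad\text{and}\qquad\mu\big(B^+(z',a(z'))\big)\le\delta
\]
for all $z=(z',y)$ in the group. The same is true with functions $b$ satisfying $b(z')\le y$ and $\mu(B^-(z',b(z')))\le\delta$.
\end{lemma}

\begin{proof}
Draw $\lceil2\ell/\delta\rceil$ frequencies independently according to $\mu$. They lie in $G$ almost surely. For fixed $z\in Y$ the sets $B^+(z',\tilde y)$ increase with $\tilde y$. So those of measure greater than $\delta$, if there are any, have an intersection of measure at least $\delta$. The sample misses this intersection with probability at most $(2R)^{-2}$. We can therefore fix a sample which, for every $z\in Y$, meets every set $B^+(z',\tilde y)$ of measure greater than $\delta$.

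Assign $z$ to a sample point $\xi$ for which the fibre of $U_\xi^+$ over $z'$ is largest. For the group assigned to $\xi$, let
\[
h(z'):=\sup\{\tilde y\le\eta^{-1}:(z',\tilde y)\notin U^+_\xi\}.
\]
Put $a:=h$ where the supremum is attained, $a:=h-\eta$ where it is finite but not attained, and $a:=0$ where the set is empty. If $\eta>0$ is small enough, then $y\le a(z')$ and $(z',a(z'))\notin U_\xi^+$ for each of the finitely many $z$ in the group. By the choice of $\xi$, the set $B^+(z',a(z'))$ contains no sample point, so its measure is at most $\delta$. The second assertion follows by reflection.
\end{proof}

\subsection{Applying the envelope bound}
The next proof is a chaining argument, of the kind used in discrepancy theory \cite{Mat}.

\begin{lemma}\label{chaining lemma}
Let $\cF'$ be any family of dimension $m$ and complexity $O(1)$, with operators $S'_z$. Let $Y'\subseteq Y$ and $R^{-1}\le\delta\le1$, and fix a sign $\pm$. Suppose that to each $z\in Y'$ is assigned a set $B_z=B^\pm(\zeta_z)$, where $\zeta_z\in\R^m$, with $\mu(B_z)\le\delta$. Then
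\[
\Big\|\max_{z\in Y'}S'_zf_{B_z}\Big\|_2\lesssim\delta^{\frac\gamma{2m}}R^{\theta+\varepsilon}.
\]
\end{lemma}

\begin{proof}
Let $\rho_j:=2^j\lceil\delta^{-1}\rceil$, and let $j_*\lesssim\ell$ be the least $j\ge0$ with $\rho_j\ge R$. Draw $\xi_1,\xi_2,\dots$ independently according to $\mu$, and put $I_j(z):=\{i\le\rho_j:\xi_i\in B_z\}$. By Chernoff's inequality and a union bound, there is a sample such that, for all $j\le j_*$ and $z,\tilde z\in Y'$,
\[
\#I_j(z)\lesssim\rho_j\delta+\ell,\qquad\text{and}\qquad I_j(z)=I_j(\tilde z)\ \Longrightarrow\ \mu(B_z\triangle B_{\tilde z})\lesssim\ell/\rho_j .
\]

Divide $Y'$ into \emph{classes of level $j$} according to the value of $I_j$. These partitions become finer as $j$ increases. By Theorem~\ref{envelope theorem}, and since $\rho_j\delta\ge1$, the number $\nu_j$ of classes of level $j$ satisfies
\begin{equation}\label{classes}
\nu_j\lesssim(\rho_j\delta+\ell)^\gamma\rho_j^{m-\gamma}\lesssim\ell\,\delta^\gamma\rho_j^m .
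\end{equation}
Choose a representative in each class, and let $B_z^j$ be the set assigned to the representative of the class of $z$ at level $j$. With $B^{-1}_z:=\emptyset$, we have
\[
f_{B_z}=\sum_{j=0}^{j_*}\big(f_{B_z^j}-f_{B_z^{j-1}}\big)+\big(f_{B_z}-f_{B_z^{j_*}}\big).
\]

The $j$th term depends only on the class $W$ of $z$ at level $j$, so we may call it $g_W$. It satisfies $\|g_W\|_2^2\lesssim\ell/\rho_j$. Apply Proposition~\ref{lossy} in each class, followed by H\"older's inequality and \eqref{classes}. This gives
\[
\sum_W\|S'_Wg_W\|_2^2\lesssim R^{\varepsilon}\frac\ell{\rho_j}\sum_W(\#W)^{1-\frac1m}\le R^{2\theta+\varepsilon}\frac\ell{\rho_j}\,\nu_j^{\frac1m}\lesssim\ell^2\delta^{\frac\gamma m}R^{2\theta+\varepsilon}.
\]
The last term has squared norm $O(\ell/R)$ for each $z$. By \eqref{single}, these terms contribute $O(\ell)$ to the square of the norm in total. This is acceptable, because $\delta^{\gamma/m}R^{2\theta}\ge1$. Take square roots and sum over the $O(\ell)$ values of $j$.
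\end{proof}

\subsection{Proof of Proposition~\ref{saving proposition}}
Let
\[
\beta:=\frac1{4m^2},\qquad\alpha:=\frac{\beta\gamma}{2m}.
\]
Use Lemma~\ref{ceiling lemma} to choose the functions $a$ with $\delta=R^{-\alpha}$, and the functions $b$ with $\delta=R^{-\beta}$. For $z\in Y$, take the functions belonging to its two groups, and write $B^+_z:=B^+(z',a(z'))$ and $B_z^-:=B^-(z',b(z'))$. A frequency $\xi\in G$ lies in neither set precisely when $\iota(\,\cdot\,,\xi)=\iota_0$ at both ends of $J(z')$, that is, when $\xi\in\Gamma(z')$. Hence
\[
f=f_{B_z^+}+f_{B_z^-\setminus B_z^+}+f_{\Gamma(z')} .
\]
We estimate the contribution of each term to $\|S_Yf\|_2$, absorbing powers of $\ell$ into~$R^\varepsilon$.

By Lemma~\ref{chaining lemma} with $\cF'=\cF$, the first term contributes $O(R^{\theta-\alpha\gamma/(2m)+\varepsilon})$.

For the second term, fix one of the $O(\ell R^\alpha)$ groups on which $a$ is given. Remove from $A$ the pairs $(z,\xi)$ with $\xi\in B^+(z',a(z'))$. This produces a family $\cF'$ of complexity $O(1)$, and $S_zf_{B_z^-\setminus B_z^+}=S'_zf_{B_z^-}$ on the group. By Lemma~\ref{chaining lemma} and a square sum over the groups, the contribution is
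\[
O\big(R^{\frac\alpha2}R^{\theta-\frac{\beta\gamma}{2m}+\varepsilon}\big)=O\big(R^{\theta-\frac\alpha2+\varepsilon}\big).
\]

For the third term, fix both $a$ and $b$. There are $O(\ell^2R^{\alpha+\beta})$ ways to do so. For each of them, apply Lemma~\ref{lowering lemma} and then Proposition~\ref{lossy} in dimension $m-1$. Since $\alpha\le\beta$ and $\theta_m-\theta_{m-1}=\frac1{2m(m-1)}\ge2\beta$, the contribution is
\[
O\big(R^{\frac{\alpha+\beta}2}R^{\theta_{m-1}+\varepsilon}\big)=O\big(R^{\theta-\beta+\varepsilon}\big).
\]
The proposition follows with $c=\varepsilon=\alpha\gamma/(4m)$.\qed

\section{Proof of Theorem~\ref{main theorem}}\label{proof}

We normalise so that $\|f\|_2=1$. Suppose that $z$ lies in a chain of sets $O_0\supseteq\dots\supseteq O_{j_*}$. Put $G_{O_0}:=\R^n\setminus\cC(O_0)$ and $G_{O_j}:=\cC(O_{j-1})\setminus\cC(O_j)$ for $j\ge1$. Then
\begin{equation}\label{telescope}
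S_zf\le\sum_{j=0}^{j_*}S_zf_{G_{O_j}}+S_zf_{\cC(O_{j_*})} .
\end{equation}
In both cases below the sets will form a tree, so that $G_O$ depends only on the node~$O$.

\subsection{Curves}
Let $m=1$. Halve the ordered set $X$ repeatedly, until only single points remain at level $j_*\lesssim\log2N$. Let $\cO_j$ be the collection of closed intervals spanned by the blocks at level $j$. These intervals are disjoint, so almost every $\xi$ crosses $O(1)$ of them. Each has at most two children, and therefore $\sum_{O\in\cO_j}\mu(G_O)\lesssim1$.

By (C1), Lemma~\ref{lowering lemma} and \eqref{single}, we have $\|S_{X\cap O}f_{G_O}\|_2^2\lesssim\mu(G_O)$. Likewise $\sum_{z\in X}\|S_zf_{\cC(\{z\})}\|_2^2\lesssim1$. So each of the $j_*+2$ terms in \eqref{telescope} contributes $O(1)$ to $\|S_Xf\|_2$.

\subsection{Passing to generic points}
From now on $m\ge2$ and $\theta:=\theta_m$. Regard $Q$ as a polynomial in $\xi$, and let $q(z)$ be one of its nonzero coefficients. Since $p$ divides~$q$, the complement of $Z(q)$ lies in $\Omega$. By (F3) and Proposition~\ref{lossy} in dimension $m-1$, the points of $X\cap Z(q)$ contribute $O(N^{\theta_{m-1}+\varepsilon})$, which is $O(N^\theta)$ for small $\varepsilon$. We discard them.

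If $z_0\notin Z(q)$, then $Q(z_0,\xi)\ne0$ for almost every $\xi$. For such $\xi$, the function $\one_A(\,\cdot\,,\xi)$ is constant near $z_0$. The vectors $u_{i,0}$ are continuous at $z_0$, and they may replace the $w_i$ in the definition of $S_z$. Dominated convergence therefore gives
\[
S_{z_0}f(x)\le\liminf_{z\to z_0}S_zf(x).
\]
By Fatou's lemma, we may assume that $X\subset\Omega$ and that the $mN$ coordinates of its points are algebraically independent over $\mathbb Q$. Then no interpolation determinant formed from these points vanishes. So a nonzero polynomial of degree at most $D$ vanishes at fewer than $\binom{D+m}m$ points of $X$.

It now suffices to find $X_0\subseteq X$ such that
\begin{equation}\label{half}
\#X_0\ge N/2\qquad\text{and}\qquad\|S_{X_0}f\|_2\lesssim N^\theta .
\end{equation}
Indeed, we can then repeat the argument with $X\setminus X_0$ and sum a geometric series.

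\subsection{Partitions of large degree}
Let $c$ be as in Proposition~\ref{saving proposition}, and let $\Lambda\ge1$ be a large constant to be chosen. If $N\le\Lambda$, then \eqref{half} follows from \eqref{single}. Otherwise put $N_j:=2^{-jm}N$, and let $j_*$ be the largest integer with $N_{j_*}\ge\Lambda$.

For $0\le j\le j_*$, let $P_j$ be given by Theorem~\ref{partitioning theorem}(i) for $X$ and $D=2^j$. Let $\cO_j$ be the collection of cells of $P_0\cdots P_j$, a polynomial of degree less than $2^{j+1}$. These collections are nested. By Theorem~\ref{partitioning theorem} and (C2),
\[
\#\cO_j\lesssim2^{jm},\qquad\max_{O\in\cO_j}\#(X\cap O)\lesssim N_j,\qquad\sum_{O\in\cO_j}\mu(\cC(O))\lesssim2^{j(m-1)} .
\]

Call $O\in\cO_j$ \emph{heavy} if $\mu(\cC(O))>\Lambda N_j^c\,2^{-j}$. There are $O(2^{jm}\Lambda^{-1}N_j^{-c})$ heavy cells in $\cO_j$, and they contain $O(N\Lambda^{-1}N_j^{-c})$ points of $X$. The $N_j$ decrease geometrically and are at least $1$, so the heavy cells of all levels contain $O(N/\Lambda)$ points. By genericity, $Z(P_0\cdots P_{j_*})$ contains $O(2^{j_*m})=O(N/\Lambda)$ points of $X$. Fix $\Lambda=O(1)$ so that at most $N/2$ points are of either kind, and let $X_0$ be the set of remaining points.

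Each $z\in X_0$ lies in a chain of cells $O_j\in\cO_j$, none of them heavy, and we apply \eqref{telescope}. If $O\in\cO_j$ meets $X_0$, then $\mu(G_O)\lesssim N_j^c\,2^{-j}$. For $j\ge1$ this holds because the parent of $O$ is not heavy, and for $j=0$ it is trivial. By (C1), Proposition~\ref{saving proposition} applies to $X_0\cap O$ and $G_O$. Hence
\[
\sum_{O\in\cO_j}\|S_{X_0\cap O}f_{G_O}\|_2^2\lesssim2^{jm}\,N_j^{2\theta-2c}\,N_j^c\,2^{-j}=N^{2\theta}N_j^{-c}.
\]
For the last term of \eqref{telescope}, let $O(z)$ be the cell of $\cO_{j_*}$ that contains $z$. Since $N_{j_*}\sim1$, the bound \eqref{single} gives
\[
\sum_{z\in X_0}\|S_zf_{\cC(O(z))}\|_2^2\lesssim N2^{-j_*}\sim N^{2\theta}.
\]
Altogether,
\[
\|S_{X_0}f\|_2\lesssim N^\theta\Big(1+\sum_{j=0}^{j_*}N_j^{-c/2}\Big)\lesssim N^\theta .
\]
This proves \eqref{half}, and with it the theorem.\qed

\section{Final remarks}\label{remarks}

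\begin{remark}
The operators $M_V$ and $H_V^*$ are of weak type $(1,1)$ with norm $O(N)$. For $m\ge2$ and $1<p\le2$, Marcinkiewicz interpolation with Theorems~\ref{intro theorem} and~\ref{variants} therefore bounds their $L^p$ norms by $O_p(N^{\frac{m+1-p}{mp}})$. The first example in Section~\ref{reduction} shows that, for $M_V$, this is sharp on every $m$-dimensional variety. The argument relies on Plancherel's theorem, and we do not obtain the sharp exponent for $p>2$ when $m\ge2$.
\end{remark}

\begin{remark}
We have not tracked the dependence of the constants on the degree of $\mathbf Z$. For curves, the bound of \cite{DP26} is polynomial in the degree, so that theorem contains information which ours does not. For $m\ge2$, the use of Ramsey's theorem makes our constants very large.
\end{remark}

\begin{remark}
Taking $w_i=0$ in Theorem~\ref{main theorem} bounds the operator $\max_{z\in X}|f_{A_z}|$, for any $m$-parameter semialgebraic family of sharp frequency cutoffs $A_z$. This includes balls, ellipsoids and polytopes with a bounded number of faces. In particular, the bound of the theorem is governed by the number of parameters, and the ambient dimension enters only through the constant.
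\end{remark}

\begin{thebibliography}{99}

\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{CDR} M. Christ, J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal operators related to the Radon transform and the Calder\'on--Zygmund method of rotations}, Duke Math. J. \textbf{53} (1986).

\bibitem{CS} K. L. Clarkson and P. W. Shor, \emph{Applications of random sampling in computational geometry, II}, Discrete Comput. Geom. \textbf{4} (1989).

\bibitem{Cor} A. C\'ordoba, \emph{Geometric Fourier analysis}, Ann. Inst. Fourier \textbf{32} (1982).

\bibitem{Dem} C. Demeter, \emph{$L^2$ bounds for a Kakeya-type maximal operator in $\R^3$}, Bull. Lond. Math. Soc. \textbf{44} (2012).

\bibitem{DP21} F. Di Plinio and I. Parissis, \emph{Maximal directional operators along algebraic varieties}, Amer. J. Math. \textbf{143} (2021); arXiv:1807.08255.

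\bibitem{DPsurvey} F. Di Plinio and I. Parissis, \emph{Maximal directional singular integrals}, arXiv:2610.02483.

\bibitem{DP26} F. Di Plinio and I. Parissis, \emph{Directional maximal functions along algebraic curves}, arXiv:2611.15517.

\bibitem{Erdos} P. Erd\H os, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. \textbf{2} (1964).

\bibitem{GRS} R. L. Graham, B. L. Rothschild and J. H. Spencer, \emph{Ramsey theory}, 2nd ed., Wiley, 1990.

\bibitem{Guth} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. \textbf{221} (2018).

\bibitem{GK} L. Guth and N. H. Katz, \emph{On the Erd\H os distinct distances problem in the plane}, Ann. of Math. \textbf{181} (2015).

\bibitem{HR} J. Hickman and K. M. Rogers, \emph{Improved Fourier restriction estimates in higher dimensions}, Camb. J. Math. \textbf{7} (2019).

\bibitem{KS} S. Karlin and W. J. Studden, \emph{Tchebycheff systems: with applications in analysis and statistics}, Interscience, 1966.

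\bibitem{Katz} N. H. Katz, \emph{Maximal operators over arbitrary sets of directions}, Duke Math. J. \textbf{97} (1999).

\bibitem{Kim} J. Kim, \emph{Almost-orthogonality principles for certain directional maximal functions}, J. Geom. Anal. \textbf{31} (2021).

\bibitem{KP} J. Kim and M. Pramanik, \emph{$L^2$ bounds for a maximal directional Hilbert transform}, Anal. PDE \textbf{15} (2022); arXiv:1909.05454.

\bibitem{Mat} J. Matou\v sek, \emph{Geometric discrepancy}, Springer, 1999.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75} (1978).

\bibitem{Sharir} M. Sharir, \emph{Almost tight upper bounds for lower envelopes in higher dimensions}, Discrete Comput. Geom. \textbf{12} (1994).

\bibitem{ST} J. Solymosi and T. Tao, \emph{An incidence theorem in higher dimensions}, Discrete Comput. Geom. \textbf{48} (2012).

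\bibitem{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, 1971.

\bibitem{Str} J.-O. Str\"omberg, \emph{Maximal functions associated to rectangles with uniformly distributed directions}, Ann. of Math. \textbf{107} (1978).

\end{thebibliography}

\end{document}
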